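# Double suspensions of homology spheres are quasispheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the double suspension of every PL homology sphere of dimension at least three, with its polyhedral metric, is quasisymmetrically equivalent to the round sphere. This answers a 1979 question of Siebenmann and Sullivan. Every triangulation of $S^5$ is a quasisphere, and there is a quasiregular map $S^5\to S^5$ whose branch set is a round circle.

## 1. Introduction

Heinonen and Keith [HK] give an analytic condition under which a metric manifold has bi-Lipschitz coordinates. The basic example with no such coordinates is the double suspension $\Sigma^2H$ of a homology $(n-2)$-sphere with $\pi_1H\ne1$. This polyhedron is homeomorphic to $S^n$ by the theorem of Cannon and Edwards [Ca, Ed].

Siebenmann and Sullivan [SS] observed that any homeomorphism $\Sigma^2H\to S^n$ sends the suspension circle to a set of Hausdorff dimension at least $n-2$. So it cannot be Lipschitz. They asked whether it can be *quasisymmetric*, that is, whether
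$$\frac{d(fx,fy)}{d(fx,fz)}\le\eta\Big(\frac{d(x,y)}{d(x,z)}\Big)$$
can hold for some homeomorphism $\eta$ of $[0,\infty)$. This is Question 12 of Heinonen and Semmes [HS]. See also [H2, §§4, 7] and the survey [DPT].

In dimension two, Bonk and Kleiner [BK] proved that Ahlfors 2-regular, linearly locally contractible spheres are quasispheres. In higher dimensions, several classical shrinking theorems are known to have no quasisymmetric version. This was shown by Semmes [Se], Heinonen–Wu [HW], Pankka–Wu [PW] and Freedman–Starbird [FS]. The positive results of [PW] assume a defining sequence that already has controlled geometry in $\mathbb R^3$. To my knowledge the Siebenmann–Sullivan question was open for every $H$ with $\pi_1H\neq1$.

**Theorem A.** Let $H$ be a closed Riemannian homology $(n-2)$-sphere, $n\ge5$, and let $C$ be the infinite metric cone over $H$. Then $C\times\mathbb R$ is quasisymmetrically equivalent to $\mathbb R^n$.

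**Theorem B.** Let a finite simplicial complex, with its polyhedral metric, be homeomorphic to a closed connected Riemannian $n$-manifold $M$, $n\geq5$. If the links of its edges are PL manifolds, it is quasisymmetrically equivalent to $M$. In particular:

1. $\Sigma^2H$ is quasisymmetrically equivalent to $S^n$ for every PL homology $(n-2)$-sphere $H$.
2. Every triangulation of $S^5$ is quasisymmetrically equivalent to $S^5$.

Such homeomorphisms are Hölder continuous in both directions [H1, Chapter 11].

**Corollary C.** There is a quasiregular map $S^5\to S^5$ of degree 120 whose branch set is a round circle.

Heinonen asked for such a map in [H2, §7]. It shows that a nonempty quasiregular branch set can have topological and Hausdorff dimension less than $n-2$. This settles Question 29 of [HS], as restated in [DPT]. I do not treat polyhedra whose singular set has dimension two or more.

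**The method.** We show that any embedding of a neighbourhood of an arc of the singular line can be changed so that a thinner neighbourhood has bounded geometry. The bound is independent of the original embedding, so the operation can be iterated.

Sections 3 and 5 place the singular line inside one cylinder together with some *plates* $D^2\times T^{n-3}\times[-\ell,\ell]$. In each plate the line forms a periodic pattern, and any number of extra periods can be inserted by a homeomorphism. The cylinder can be made thin, at the cost of distorting the plates. Section 4 repairs this distortion by inserting periods and winding them into a fine fabric. Sections 6 and 7 carry out the iteration.

The winding iterates the shear-and-rotate device of Andrews and Rubin [AR], on nested patterns in the spirit of Blankinship [Bl]. We also use Nash's twists [Na], Stallings' engulfing argument [St], and the method of Tukia and Väisälä [TV] of making the same modification on all pieces of the same type.

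## 2. Conventions and cited results

Put $X=C\times\mathbb R$, $k=n-3$ and $\pi=\pi_1H$. Then $H_1(\pi)=H_2(\pi)=0$, and $X$ is a topological $n$-manifold [Ca, Ed].

Write points of $X$ as $(x,t)$, with $|x|$ the distance to the cone point. Identify $\Gamma=\{0\}\times\mathbb R$ with $\mathbb R$. The complement $X\setminus\Gamma=H\times(0,\infty)\times\mathbb R$ has a natural smooth structure, with $w_1=w_2=0$. A map between subsets of $X$ is *planar* if it is the identity in the $H$ coordinate and is induced by a map of the coordinates $(|x|,t)$.

*Halving at $p$* is the dilation with centre $p$ and ratio $1/2$, where $p\in\Gamma$ or $p\in\mathbb R^n$. A map is *self-similar at $p$* if, near $p$, it conjugates halving at $p$ to halving at the image of $p$. A *homothety* of $\mathbb R^n$ is a map $z\mapsto cz+v$ with $c>0$.

The *distortion* of an immersion at a point is the ratio of the extreme singular values of its derivative. A family of embeddings is *precompact* if every sequence has a subsequence converging locally uniformly to an embedding.

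We use the following results. In (T1), (T2) and (T6), manifolds have dimension at least 5 and no boundary.

**(T1) Disc theorem** [Ki]. Two locally flat, orientation-preserving embeddings of the closed $n$-ball in a connected oriented $n$-manifold differ by a compactly supported homeomorphism.

**(T2) Smoothing** [KS, Essays I, IV]. Smooth structures on $M$, fixed near a closed set $A$, are classified up to concordance by $[M\text{ rel }A,\mathrm{TOP/O}]$, naturally under restriction. The space $\mathrm{TOP/O}$ is 2-connected. Concordant structures are isotopic rel $A$, by an isotopy smaller than any given positive continuous function. Concordances given near a closed set extend. A manifold homotopy equivalent to $S^1$ is smoothable.

**(T3) Deformation** [EK, Theorem 5.1]. Let $U$ be an open neighbourhood of a compact set $A$ in a manifold. Embeddings of $U$ close to the inclusion can be deformed to equal the inclusion on $A$. The deformation depends continuously on the embedding and is supported in a compact subset of $U$. Agreement with the inclusion on a fixed neighbourhood of a closed set is preserved on that closed set.

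**(T4) Surgery** [FQ, §§11.5, 11.6; Wa, §15B; see also DH]. Consider compact aspherical topological manifolds of dimension at least 4 with free abelian fundamental group. A homotopy equivalence between them that is a homeomorphism on the boundary is homotopic rel boundary to a homeomorphism. Also, a closed orientable 3-manifold with an epimorphism $\pi_1\to\mathbb Z$ having perfect kernel bounds a homotopy circle inducing that epimorphism.

**(T5) Engulfing** [St]. Let $U$ be open in a PL $n$-manifold $Y$ without boundary, with $(Y,U)$ $p$-connected and $p\le n-3$. If $L$ is a closed subpolyhedron of dimension at most $p$ and $L\setminus U$ is compact, a compactly supported isotopy moves $U$ over $L$.

**(T6) Approximation** [Su; TV, §4]. Suppose a homeomorphism of Lipschitz manifolds is locally bi-Lipschitz near a closed set $A$. It can be approximated rel $A$, within any positive continuous error, by a locally bi-Lipschitz homeomorphism. The same holds in the quasiconformal category.

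**(T7)** The $K$-quasiconformal embeddings of a fixed Euclidean domain in $\mathbb R^n$ are precompact modulo homotheties [Vä, §§19–21]. A homeomorphism of connected doubling spaces is quasisymmetric if it is *weakly quasisymmetric*, meaning that $d(x,y)\le d(x,z)$ implies $d(fx,fy)\le c\,d(fx,fz)$ [H1, Theorem 10.19].

## 3. Periodic plates

Let $N=D^2\times T^k$, with coordinates $(y,\xi_1,\dots,\xi_k)$, where $\xi_i\in S^1=\mathbb R/\mathbb Z$. Throughout this section fix a commutator $g=[g_1,g_2]\in\pi$ and a region $R=\{|x|<1,\ t_1<t<t_2\}\subset X$.

### 3.1. A nested pattern

There is a homology 3-sphere whose fundamental group maps onto $\pi$. Indeed, write each of finitely many generators of $\pi$ as a product of commutators of words in these generators. The resulting presentation complex is acyclic. Thicken it to a 4-dimensional handlebody and take the boundary.

Every knot in a homology 3-sphere is homotopic to one with trivial Alexander polynomial [AuR]. So for $\nu=1,2$ there is a knot exterior $E_\nu$ with these properties:

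- Its infinite cyclic cover is acyclic.
- A homomorphism $\pi_1E_\nu\to\pi$ kills the meridian and sends the longitude to $g_\nu$.

Regard $D^2\times S^1$ as the exterior of one Borromean ring, with the other two rings in $\{|y|<1/2\}$. Replace thin tubular neighbourhoods of those two by $E_1,E_2$, exchanging meridians and longitudes. Call the result $\widehat E$.

The two replaced rings form an unlink, and the third represents the commutator of their meridians. Hence the two homomorphisms extend to $\pi_1\widehat E\to\pi$. The extension kills the circle $\{y\}\times S^1$, $y\in\partial D^2$, and sends $\partial D^2$ to a conjugate of $g^{\pm1}$.

We now drop the index $\nu$ and do everything for both values. Let $I=[0,\frac12]$ and $I'=[\frac12,1]$ be arcs of $S^1$, and put $V_i=E\times I^{i-1}$ for $1\le i\le k$.

There is a compact manifold $M_i\simeq S^1$ with $\partial M_i=\partial V_i$, inducing the natural map $\pi_1\partial V_i\to H_1(E)=\mathbb Z$. For $i=1$ it is the solid torus just removed. For $i=2$ use (T4). For $i\ge3$, use the usual interior surgeries on circles and 2-spheres in the parallelizable manifold $V_i$, as in [Ke]. They kill its perfect commutator subgroup and keep the cyclic cover acyclic.

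Put $N_0=\widehat E\times T^{k-1}$. Let $N_1$ be $N_0$ with each of its two copies of $V_k$ replaced by $M_k$.

**Lemma 1.** There is a homeomorphism $N_1\to N$, equal to the identity near the boundary, with the following property. The images of the two copies of $M_k$ have an open neighbourhood $O\subset\{|y|<1/2\}$, and there are smooth real functions $u_i=u_i(y,\xi_1,\dots,\xi_i)$, vanishing near $\partial N$, such that
$$u_i\equiv\xi_i\pmod 1\quad\text{on }O,\qquad 1\le i\le k.\tag{1}$$

*Proof.* Replace $V_i\times I$ by $M_{i+1}$ in $V_i\times S^1$. The $\mathbb Z^2$-cover of the result is a chain of contractible copies of $\widetilde M_{i+1}$, joined by acyclic copies of $\widetilde V_i\times I'$. It is therefore contractible. By (T4),
$$(V_i\times I')\cup M_{i+1}\cong M_i\times S^1\quad\text{rel boundary}.$$
The circle coordinate is null-homotopic on the image of $M_{i+1}$, because the boundary carries the fundamental group.

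Multiply these homeomorphisms by the remaining circles and compose them. We obtain $N_1\cong N$. We also obtain compact sets $Z_i\subset D^2\times T^i$, the images of the copies of $M_i$, with $Z_{i+1}\subset Z_i\times S^1$ and with $\xi_i$ null-homotopic on $Z_i$. For $i=1$ this last property holds because the Borromean linking numbers vanish. Extend a real lift of $\xi_i$ near $Z_i$ to a function $u_i$, and take $O$ close to $Z_k$. ∎

### 3.2. A self-embedding

The parallelizable manifold $\widehat E\times D^k$ has a 2-dimensional spine, and $w_1=w_2=0$ on $R\setminus\Gamma$. Immersion theory and general position give a smooth embedding $\widehat E\times D^k\subset R\setminus\Gamma$ inducing our homomorphism to $\pi$.

Embed $T^{k-1}\times[0,1]$ in $D^k$ so that $I^{k-1}\times\{1\}\subset\partial D^k$. This embeds $N_0\times[0,1]$ in $R$. Write $V=V_k$. Each copy of $V\times\{1\}$ lies on the boundary of $\widehat E\times D^k$.

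For each copy of $V$, choose a small closed metric ball $B\subset R$ centred at a point $p\in\Gamma$. Its frontier is the suspension $\Sigma H$. Join $B$ to $V\times\{1\}$ by a 1-handle missing $\Gamma$, and put
$$A^0=(V\times[0,1])\cup(\text{1-handle})\cup B.$$
The top boundary of $A^0$ is $V^0=V\#\Sigma H$. Inclusion in $R\setminus\Gamma$ and abelianization define an epimorphism
$$\pi_1(V^0\setminus\Gamma)=\pi_1E*\pi\longrightarrow\pi\times\mathbb Z.$$

Choose disjoint circles $c_1,\dots,c_r\subset V^0\setminus\Gamma$ normally generating its kernel. The complement in $R\setminus\Gamma$ of everything constructed so far still has fundamental group $\pi$. This is because, apart from the balls, we have removed only neighbourhoods of complexes of codimension at least three. So the $c_i$ bound disjoint embedded discs in this complement.

Attach the corresponding 2-handles to $A^0$. Call the result $A$ and its top boundary $V^+$.

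Define $e:A^0\to A^0$ to be $(v,s)\mapsto(v,s/2)$ on $V\times[0,1]$ and halving on $B$. Let it send the 1-handle to a thinner and longer one, so that $e$ pushes $A^0$ off a collar of $V^0$. Then
$$W=\overline{A\setminus e(A^0)}=(V^0\times[0,1])\cup(\text{2-handles})$$
has $\pi_1(W\setminus\Gamma)=\pi\times\mathbb Z$ and $\pi_1W=\mathbb Z$.

Tildes will denote the corresponding infinite cyclic covers, and $\Lambda=\mathbb Z[\mathbb Z]$. The space $\widetilde V^0$ is acyclic. So the reduced homology of $\widetilde W$ is $H_2(\widetilde W)=H_2(\widetilde W,\widetilde V^0)=\Lambda^r$, with the handle cores as basis.

Every class in this group is represented by a sphere missing $\Gamma$. Indeed, removing $\widetilde\Gamma$ does not change $H_2$, and the complement has fundamental group $\pi$, with $H_2(\pi)=0$.

Extend each handle core through the collar, and add to it such a sphere representing the opposite class. General position gives disjoint properly embedded discs $d_i\subset W\setminus\Gamma$ with $\partial d_i=e(c_i)$ and
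$$[d_i]=0\quad\text{in }H_2(\widetilde W,\widetilde V^0).\tag{2}$$
Since $w_2=0$, the framings of the $e(c_i)$ extend over the $d_i$. So $e$ extends to an embedding $A\to A$ that takes the 2-handles to neighbourhoods of the $d_i$. It satisfies $e^{-1}(\Gamma)=\Gamma\cap A$.

Let $U=\overline{A\setminus e(A)}$, and form $Q$ from $U$ by gluing $V^+$ to $e(V^+)$ by $e$. Near $\Gamma$ the space $Q$ is locally homeomorphic to $X$. Thus $Q$ is a compact topological $n$-manifold with boundary $\partial V\times S^1$.

**Lemma 2.** $Q\cong M_k\times S^1$ rel boundary.

*Proof.* The space $W$ is obtained from a collar of $V^+$, and also from $U$, by attaching $r$ handles of index $n-2\ge3$. Hence $V^+$ and $U$ have fundamental group $\mathbb Z$, and $\pi_1Q=\mathbb Z^2$. For $S=V^+$ or $S=U$, reduced homology fits in an exact sequence
$$0\to H_{n-2}(\widetilde W,\widetilde S)\to\overline H_*(\widetilde S)\to H_2(\widetilde W)\to0.\tag{3}$$
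The submodule is free on the belt spheres. These are the belt spheres of the old handles if $S=V^+$, and of the new handles if $S=U$.

The inclusion $i:V^+\to U$ induces the identity on the quotient in (3). On the submodule, its matrix consists of the equivariant intersection numbers of the old cocores with the discs $d_j$. These vanish by (2).

The map $e:V^+\to U$ takes belt spheres to belt spheres, so it is an isomorphism on the submodule. It is zero on the quotient, again by (2).

Therefore $i_*-\lambda e_*$ is an isomorphism over $\Lambda[\lambda^{\pm1}]$. This is the Mayer–Vietoris map for the universal cover of $Q$, which is thus acyclic. So $Q$ is aspherical. The identity of the boundary extends to a homotopy equivalence $Q\to M_k\times S^1$, and (T4) applies. ∎

### 3.3. Inserting periods

Let $\mathcal A$ be the union of $N_0\times[0,1]$ and the two copies of $A$. Extend $e$ to $\mathcal A$ by $e(v,s)=(v,s/2)$. The set $\mathcal A_\infty=\bigcap_je^j(\mathcal A)$ meets $\Gamma$ only in the centres $p_1,p_2$ of the two balls.

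By Lemmas 1 and 2, gluing the two ends of $\overline{\mathcal A\setminus e(\mathcal A)}$ gives $N\times S^1$. Pass to the cyclic cover in the direction of $e$. We get an embedding
$$\iota:N\times[t_0,\infty)\to e(\mathcal A)\setminus\mathcal A_\infty,\qquad e(\iota(v,t))=\iota(v,t+1).$$
It has the following properties:

- Its image contains $e^j(\mathcal A)\setminus\mathcal A_\infty$ for large $j$.
- $\iota^{-1}(\Gamma)\subset O\times\mathbb R$.
- Near $\partial N$ it is the smooth map $(v,t)\mapsto(v,c\,2^{-t})$.

We may translate the coordinate $t$ at will. The sets $\mathcal A_t=\iota(N\times[t,\infty))\cup\mathcal A_\infty$ are compact, and $e(\mathcal A_t)=\mathcal A_{t+1}$.

Given $\ell_0>0$, a *stretching* is a homeomorphism $w$ of $N\times\mathbb R$ such that, for some integer $m\ge0$:

- $w$ is the identity for $t\le-\ell_0$;
- $w(v,t)=(v,t-m)$ for $t\ge\ell_0+m$;
- $w$ has the form $\mathrm{id}\times\theta$ on $\partial N\times\mathbb R$.

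**Lemma 3.** Suppose $t_0<-\ell_0$. For every stretching $w$ there is a homeomorphism $\chi_w$ of $X$ that equals $\iota w\iota^{-1}$ on the image of $\iota$ and $e^{-m}$ on $\mathcal A_{\ell_0+m}$. It is supported in the union of $\mathcal A_{-\ell_0}$ and an arbitrarily thin outer collar of $\partial N_0\times[0,1]$.

*Proof.* The two formulas agree where both apply, and they define a homeomorphism of $\mathcal A_{-\ell_0}$. The frontier of this set consists of $\iota(N\times\{-\ell_0\})$, $N_0\times\{0\}$ and part of $\partial N_0\times[0,1]$. The first two pieces are fixed. On the third, the map reparametrizes an interval, fixing its endpoints. Undo this reparametrization across the collar. ∎

## 4. Removing the distortion of a plate

**Lemma 4.** Let $S$ be $\mathbb R$ or $T^k\times(\text{interval})$, and let $F:D^j\times S\to\mathbb R^n$ be a smooth embedding of codimension zero. Suppose that $F|_{0\times S}$ has distortion at most $K$. Suppose also that $F$ has distortion at most $K$ at the points of $0\times S$ outside a compact interior set $S_0$. After precomposition with a diffeomorphism supported near $S_0$, the distortion of $F$ along $0\times S$ is bounded in terms of $K$ alone.

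*Proof.* Split the target into the tangent and normal spaces of $F(0\times S)$. In a suitable smooth orthonormal normal frame,
$$DF=\begin{pmatrix}A&B\\0&P\end{pmatrix}$$
with $P$ positive symmetric. Take a cutoff $\phi$ equal to 1 on $S_0$. Replace $B$ by $(1-\phi)B$ and $P$ by $(1-\phi)P+\phi\|A\|\mathrm{Id}$. The new matrix has bounded distortion and is joined to the old one through isomorphisms. The tubular neighbourhood theorem realizes the change. ∎

**Proposition 5.** There is $\ell_0$, and for each $K$ there is $K'$, with the following property. Let $\ell\ge\ell_0$, and let $F:N\times[-\ell,\ell]\to\mathbb R^n$ be a smooth embedding with distortion at most $K$ where $|t|\ge1$. Then for some smooth stretching $w$, the map $F\circ w$ has distortion at most $K'$ on $O\times[-\ell,\ell+m]$.

The constants depend on the functions $u_i$. They do not depend on the behaviour of $F$ where $|t|<1$.

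*Proof.* **Step 1: the core.** Let $f$ be the restriction of $F$ to the core $\{y=0\}$. Let $\phi(t)$ be a cutoff equal to 1 on $[-1,1]$ and supported in $(-2,2)$. Write $g_0$ for the flat metric on the core and $g_f$ for the induced metric. For $L$ large, $g_f+L^2\phi^2g_0$ has distortion at most $2K$ relative to $g_0$.

Let $\xi$ be one of the coordinates $\xi_1,\dots,\xi_k,t$, and let $\nu_1,\nu_2$ be an orthonormal normal frame. For a large integer $h$, Nash's twist
$$f+\frac{L\phi}{2\pi h}\big(\cos(2\pi h\xi)\,\nu_1+\sin(2\pi h\xi)\,\nu_2\big)$$
adds $L^2\phi^2d\xi^2+O(1/h)$ to the induced metric. It is a small normal graph over $f$, so it is realized by an isotopy supported in $F(\operatorname{int}N\times(-2,2))$.

Apply this successively for all $k+1$ coordinates, and then apply Lemma 4. After precomposition with a diffeomorphism supported in $\operatorname{int}N\times(-3,3)$, the map $F$ has distortion bounded in terms of $K$ on
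$$\{|t|\ge3\}\cup\{|y|\le\delta\}\tag{4}$$
for all small $\delta>0$. It remains to find a stretching that maps $O\times\mathbb R$ into (4), with distortion there bounded independently of $\delta$.

**Step 2: the winding.** Put $\mu=1+\max_i\sup|u_i|$, $b=6+k\mu$ and $a=b+4\mu$. Use the coordinate $T=t+a$. Fix a smooth, odd, compactly supported function $\kappa:\mathbb R\to[-1,1]$ with $|\kappa'|\le1/(2\mu)$ and $\kappa=1$ on $[a-b,a+b]$.

Choose a smooth even function $\varepsilon:\mathbb R\to(0,1]$, depending continuously on $\delta$, such that
$$|\varepsilon'|\le1,\qquad\varepsilon=\delta\ \text{ on }[a-3,a+3],\qquad\varepsilon(T)=1\ \text{ if }\big||T|-a\big|\ge5.$$
The number $c=\int_0^\infty(\varepsilon^{-k-1}-1)\,dT$ tends to infinity as $\delta\to0$. Decrease $\delta$ until $c$ is an integer.

Define odd diffeomorphisms of $\mathbb R$ by
$$\Theta_i(0)=0,\qquad\Theta_i'=(\varepsilon\circ\Theta_i)^i\quad(0\le i\le k+1),\qquad\alpha_i=\Theta_i^{-1}\Theta_{i+1}.$$
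Then $\alpha_i'=\varepsilon\circ\Theta_{i+1}$. Let $\alpha_i$ act on the last coordinate of $N\times\mathbb R$.

Put $\kappa_i=\kappa\circ\Theta_i$ and $r_i(s)=\int_{-\infty}^s\kappa_i$. Since $\kappa_i$ is odd, $r_i$ has compact support. Take a cutoff $\rho(y)$ equal to 1 for $|y|\le1/2$ and to 0 near $\partial D^2$. For $1\le i\le k$, let $\Psi_i$ change only $\xi_i$ and the last coordinate $s$, by
$$s\mapsto s'=s-\kappa_i(s)\,u_i(y,\xi_1,\dots,\xi_i),\qquad\xi_i\mapsto\xi_i+\rho(y)\,r_i(s').$$
This is a diffeomorphism. It is a vertical reparametrization with derivative in $[\frac12,\frac32]$, followed by a rotation on each level.

Let $\Xi$ be a diffeomorphism that acts radially on each disc $D^2$, equals $y\mapsto\varepsilon(T)y$ for $|y|\le1/2$, and is the identity near $\partial D^2$ and where $\varepsilon=1$. Set
$$w=\Xi\,\alpha_0\,\Psi_1\,\alpha_1\cdots\Psi_k\,\alpha_k.$$

On $\partial N\times\mathbb R$ this is $\mathrm{id}\times\Theta_{k+1}$. Outside a fixed range of $T$ it is translation by $\pm c$. After a translation of the source it is therefore a stretching, with $m=2c$ and with $\ell_0$ independent of $\delta$. It maps $O\times\mathbb R$ into (4).

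**Step 3: the derivative.** Follow a point $(y,\xi,s)\in O\times\mathbb R$ through the composition. Let $t_i$ be its last coordinate just after $\alpha_i$, and put $T_i=\Theta_i(t_i)$ and $\varepsilon_i=\varepsilon(T_i)$.

The coordinates $y,\xi_1,\dots,\xi_i$ are still unchanged when $\Psi_i$ is applied. So (1) gives $du_i=d\xi_i$ at that stage. Also $T_{i-1}=\Theta_i(t_i-\kappa_i(t_i)u_i)$. Both $\Theta_i$ and $\log(\varepsilon\circ\Theta_i)$ are 1-Lipschitz for $i\ge1$, so
$$|T_i-T_{i-1}|\le\mu,\qquad |\log\varepsilon_i-\log\varepsilon_{i-1}|\le\mu.$$

Suppose first that no $T_i$ is within distance 5 of $\pm a$. Then every $\varepsilon_i$ equals 1, and every factor of $w$ has uniformly bounded derivative and inverse derivative.

Otherwise $\kappa$ is identically $1$, or identically $-1$, near all the $T_i$. Write $(y^*,\xi^*,t_0)$ for the image point. Then
$$d\xi_i^*=\pm dt_i,\qquad dt_k=\varepsilon_k\,ds,\qquad dt_{i-1}=\varepsilon_{i-1}(dt_i\mp d\xi_i),\qquad dy^*=\varepsilon_0\,dy+\varepsilon'(t_0)\,y\,dt_0.$$
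These equations give $\|Dw\|\le C\varepsilon_0$. Solving them for $ds$, $d\xi_i$ and $dy$ gives $\|(Dw)^{-1}\|\le C/\varepsilon_0$. The constant $C$ is independent of $\delta$. ∎

## 5. A periodic model of $X$

Let $P=\{|x|<1\}\subset X$ and $P_0=\{|x|<1,\ -1<t<2\}$. The *boxes* of a map $f$ on $P$ are the maps $(x,s)\mapsto f(x,s+i)$ on $P_0$, for $i\in\mathbb Z$. We use the same word for their images.

A *tube* is a map $P\to X$ of the form $(x,s)\mapsto(\rho(s)x,\theta(s))$, where $\rho$ is positive and continuous and $\theta$ is an increasing homeomorphism of $\mathbb R$.

**Plates and a tube.** Choose finitely many commutators generating $\pi$. Carry out Section 3 for each, in disjoint regions $R$ with $0<t<1$. Take $\ell_0$ large enough for all of them in Proposition 5.

At each centre $p_\nu$, consider the two *ray tubes*
$$(x,s)\mapsto(\delta2^{-s}x,\ p_\nu-2^{-s}),\qquad(x,s)\mapsto(\delta2^{s}x,\ p_\nu+2^{s}).$$
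The map $e$ shifts their boxes by one. For $\delta$ small, their boxes close to $p_\nu$ have the form $\iota\circ\zeta$. Here $\zeta:P_0\to O\times\mathbb R$ is a vertical translate of one of finitely many fixed embeddings, and its height is bounded by a constant $c$ independent of small $\delta$. Call these *ray boxes*.

Put $\ell=\ell_0+c$. Translate the last coordinate of $\iota$ so that $\mathcal A_{-\ell-1}$ is defined and meets $\Gamma$ only very close to $p_1,p_2$. The *plate* is $\iota(N\times[-\ell,\ell])$. Its *active part* is $\iota(N\times[-\ell_0,\ell_0])$, and its *slab* is $\iota(N\times(-1,1))$.

The circle $\iota(\partial D^2\times\{0\}\times\{0\})$ represents $g^{\pm1}$ up to conjugacy. By general position, as in §3.2, an embedded annulus in $\{|x|\le1\}$ joins it to $\{|x|=1\}$ and otherwise misses $\Gamma$ and all the sets $\mathcal A$. Together with $\iota(D^2\times\{0\}\times\{0\})$, this annulus is the core of a 2-handle attached to $\{|x|\ge1\}$.

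Repeat everything by integer translations. Choose an integer $q\ge1$ and a thin tube $\tau$ such that:

- $\tau(x,s+q)$ is the unit translate of $\tau(x,s)$;
- the closure of $\tau(P)$ lies in $\{|x|<1\}$ and misses the annuli and the sets $\partial N_0\times[0,1]$;
- $\tau$ follows each ray tube from a box outside $\mathcal A_{-\ell}$ to a box inside $\mathcal A_\ell$, and every box of $\tau$ meeting a plate is a ray box.

**Lemma 6.** Choose a stretching $w$ for each of finitely many plates, and let $\chi$ be the product of the maps $\chi_w$. There is a tube $\tau'$, equal near each end to $\tau$ up to an integer shift of $s$, such that every box of $\chi\tau'$ is of one of two kinds:

(a) a box of $\tau$ that misses the active parts of the chosen plates;

(b) a map $\iota w\zeta$, with $\zeta$ as above and $\zeta(P_0)\subset O\times[-\ell,\ell+m]$.

*Proof.* At each centre $p_\nu$ of a chosen plate, follow both ray tubes for $m$ more boxes, and apply $e^m$ to the part of $\tau$ between them. This defines $\tau'$.

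A box of $\tau'$ that meets $\iota(N\times[-\ell_0,\ell_0+m])$ is a ray box and gives (b). Any other box lies either where $\chi_w$ is the identity or where $\chi_w=e^{-m}$, and gives (a). ∎

**Lemma 7.** There are a smooth structure $\sigma$ on $X$ and a smoothly embedded cylinder $\mathcal T\cong D^{n-1}\times\mathbb R$, both equivariant under unit translation, with these properties:

1. The plate parametrizations $\iota$ are $\sigma$-smooth.
2. Outside the slabs, the plates and the closure of $\tau(P)$ lie in $\operatorname{int}\mathcal T$.

*Proof.* Work in $Y=X/\mathbb Z=C\times S^1\simeq S^1$, and start with any smoothing of $Y$.

Each plate has a product neighbourhood that retracts to a torus $\{y\}\times T^k\times\{0\}$ with $y\in\partial D^2$. This torus is null-homotopic in $Y\setminus\Gamma$: the factor $T^{k-1}$ contracts in $D^k$, and the remaining circle is trivial in $\pi$. So near the torus, our smoothing is concordant to the natural one, for which $\iota$ is smooth. By (T2) it is concordant to the product smoothing near the whole plate. Extending these concordances gives $\sigma$.

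Let $\mathcal R\subset Y$ be the compact set described in (2). Let $Y_2$ be the union of $\{|x|>1\}$ with thin open 2-handles around the cores constructed above. Then $Y_2$ misses $\mathcal R$. The handles kill $\pi$, so $\pi_1Y_2=\mathbb Z$ and $(Y,Y_2)$ is 2-connected. Let $Y_1$ be an open tubular neighbourhood of a circle generating $\pi_1Y$. Its inclusion in $Y$ is a homotopy equivalence.

Triangulate $Y$. By (T5), move $Y_2$ over the 2-skeleton. The simplices now contained in $Y_2$ form a subcomplex whose complementary complex, in the barycentric subdivision, is compact and has dimension at most $n-3$. Move $Y_1$ over that complex by (T5). Then stretch it along the join lines until the two open sets cover $Y$.

Undoing the first isotopy, we find that $\mathcal R$ lies in an isotopic image of $Y_1$. By (T2) this open set is diffeomorphic to $\mathbb R^{n-1}\times S^1$. Take a large closed disc bundle in it and lift to $X$. ∎

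## 6. Beads

**Lemma 8.** If a metric cone $Z$ over a compact space is a topological $n$-manifold, $n\ge5$, there is a homeomorphism $j:Z\to\mathbb R^n$ with $j(z/2)=j(z)/2$.

*Proof.* Take a chart $j_0$ sending the vertex to 0, and let $B$ be the preimage of the closed unit ball. Choose $m$ with $2^{-m}B\subset\operatorname{int}B$. By (T1), some homeomorphism from $B$ to the unit ball equals $j_0$ on $\partial B$ and $j_0(2^mz)/2$ on $2^{-m}B$. Extend its restriction to the shell between these balls equivariantly, and precompose with $z\mapsto|z|^{m-1}z$. ∎

Apply this to $X$, which is a cone with vertex $0$. The maps
$$\beta_\mp(x,t)=2^{\pm t-1}\Big(\frac{x}{1+|x|},\ \pm1\Big)$$
identify $X$ with the sectors $\{|x|<t\}$ and $\{|x|<-t\}$. Each map $j\beta_\mp$ defines a smoothing of $Y$, and by (T2) this smoothing is isotopic to $\sigma$ by an isotopy that is small at infinity. Lifted and transported to the sector, the isotopy extends by the identity. So we may fix $j$ such that both $j\beta_-$ and $j\beta_+$ are $\sigma$-smooth embeddings.

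A germ at $a\in\Gamma$ is *standard* if it has the form $z\mapsto p+2^mj(z-a)$, with $m\in\mathbb Z$ and $p$ a dyadic rational point. Standard germs are self-similar. By (T1), any embedding with the orientation of $j$ can be made standard at $a$ by a change in an arbitrarily small neighbourhood of $a$.

Let $\Delta=\{|x|\le\min(t,1-t)\}$, a double cone with *tips* 0 and 1. A *bead* is an embedding $b:\Delta\to\mathbb R^n$ that agrees with a standard germ near each tip. Beads exist by the preceding remark.

**Proposition 9.** There is a precompact family $\mathcal K$ of embeddings $P_0\to\mathbb R^n$ such that, for every bead $b$, there exist:

- a homeomorphism $\eta$ of $\Delta$, equal to the identity on $\partial\Delta$ and near the tips;
- a planar embedding $\upsilon:P\to\operatorname{int}\Delta$ that maps $\Gamma$ increasingly onto $(0,1)$ and, near each end, conjugates the outward shift by $q$ to halving at the corresponding tip;

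such that every box of $b\eta\upsilon$ is homothetic to a member of $\mathcal K$.

*Proof.* Here "bounded" means bounded independently of $b$, and $X$ carries the smooth structure $\sigma$.

Let $\beta:X\to\operatorname{int}\Delta$ be $\beta_-$ for $t\le0$ and $1+\beta_+$ for $t\ge0$. Call a homeomorphism of $X$ *admissible* if it is the identity for large $|t|$ and its displacement tends to zero at infinity. Conjugation by $\beta$ turns an admissible homeomorphism into a map $\eta$ of the required kind.

Put $F=b\beta$ and $\Omega=F(X)$. Near each end, $F$ is $j\beta_\mp$ followed by a homothety. By (T2), applied rel the two ends, an admissible change makes $F$ a diffeomorphism onto $\Omega$.

*The cylinder.* Near the ends, $F|_{\mathcal T}$ has bounded distortion by periodicity. By Lemma 4 we may assume that $F$ has bounded distortion along the whole axis of $\mathcal T$.

Choose a smooth $\varepsilon:\mathbb R\to(0,1]$ with $|\varepsilon'|\le1$, equal to 1 near the ends and very small on a long interval. Solve $\Theta'=\varepsilon\circ\Theta$ with $\Theta(s)=s$ near $-\infty$. Adjust $\varepsilon$ so that $\Theta$ is an integer translation near $+\infty$. In the coordinates of $\mathcal T$, the embedding
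$$G(y,s)=F\big(\varepsilon(\Theta(s))\,y,\ \Theta(s)\big)$$
then has bounded distortion.

Let $\omega(x,t)=(x,\Theta(t))$. By (T2), an admissible change turns $F\omega$ into a diffeomorphism $F_1:X\to\Omega$. The embeddings $F_1|_{\mathcal T}$ and $G$ agree near both ends. Since $\Omega$ is simply connected and $n\ge5$, their axes are isotopic with compact support.

Their normal framings differ by an element of $\pi_1SO(n-1)=\mathbb Z/2$. If necessary, insert one full rotation of $D^{n-1}$ into $G$ over a unit interval. This keeps the distortion bounded. By the tubular neighbourhood theorem, a compactly supported change of $F_1$ now gives $F_1|_{\mathcal T}=G$.

*The plates.* By Lemma 7, on every plate $F_1\iota$ has bounded distortion where $|t|\ge1$. Apply Proposition 5 to all plates in a large compact range, beyond which $F_1$ has its periodic form. Let $\chi$ and $\tau'$ be given by Lemma 6.

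Each box of $F_1\chi\tau'$ now falls into one of three cases:

- It lies near an end, and is homothetic to one of finitely many fixed maps.
- It is $G$ composed with a box of $\tau$ contained in $\operatorname{int}\mathcal T$.
- It is $(F_1\iota w)\circ\zeta$.

In the last two cases it is an embedding of bounded distortion composed with a translate of one of finitely many fixed embeddings. By (T7), all these boxes lie, modulo homotheties, in a precompact family independent of $b$.

Finally, $F_1\chi=b\beta\eta_0\omega$ for some admissible $\eta_0$. Take $\eta=\beta\eta_0\beta^{-1}$ and $\upsilon=\beta\omega\tau'$. ∎

We next replace the precompact family by a finite one.

**Lemma 10.** There is a finite set $\mathcal B$ of beads with the following property. Let $f=b\eta\upsilon$ be as in Proposition 9. After precomposition with a homeomorphism of $P$, supported in $\{|x|\le3/4\}$ and $q$-periodic near the ends, $f$ is standard at every integer and each map $f(\cdot+i)|_\Delta$ is homothetic to a member of $\mathcal B$.

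*Proof.* Let $f_i$ be the boxes of $f$. Define $s_i(z)=2^{m_i}(z+v_i)$ by
$$2^{m_i}\le|f(i+1)-f(i)|<2^{m_i+1},\qquad v_i=\lfloor2^{-m_i}f(i)\rfloor\in\mathbb Z^n.$$
The maps $s_i^{-1}f_i$ lie in a fixed compact family of embeddings. Consecutive boxes overlap, so $m_{i+1}-m_i$ is bounded. It follows that the maps $s_i^{-1}s_{i+1}$ lie in a fixed finite set.

The images of the tips of $b$ are dyadic points, so these normalized data are $q$-periodic near the ends. Every choice below depends only on the normalized data. Periodicity is therefore preserved.

*Vertices.* Cover the compact family by finitely many small closed neighbourhoods of reference maps. By (T3), change $f$ inside each ball $B(i,1/3)$ so that $s_i^{-1}f_i$ equals a reference map on $B(0,1/4)$. The deformations are continuous, so the normalized maps still form a precompact family near $\Delta$.

*Edges.* There are now finitely many possible restrictions of $s_i^{-1}f_i$ to $B(0,1/4)\cup B(1,1/4)$. For each possibility, again choose finitely many reference maps. Apply (T3) in $\{|x|<3/4,\ 0.1<t<0.9\}$, keeping the closed balls of radius $1/5$ fixed. This leaves finitely many possible normalized maps on $\Delta\cup B(0,1/5)\cup B(1,1/5)$.

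*Standard germs.* For each of the finitely many vertex maps, fix a change inside $B(0,1/5)$ that makes it standard at 0. Apply this change at every vertex of that type. The resulting normalized maps on $\Delta$ form the set $\mathcal B$. ∎

Divide each interval $[2^{-m-1},2^{-m}]$, $m\ge1$, in the same way into $q$ dyadic intervals, and reflect about $1/2$. This partitions $(0,1)$ into intervals $I_i$, $i\in\mathbb Z$, listed in increasing order. Let $a_i$ be the similarity of $X$ taking $[0,1]$ increasingly onto $I_i$. The *children* $a_i(\Delta)$ lie in $\operatorname{int}\Delta$. Consecutive children meet in one point, called a *joint*.

**Proposition 11.** For every $b\in\mathcal B$ there is a homeomorphism $\varphi_b$ of $\Delta$, equal to the identity on $\partial\Delta$ and self-similar at the tips, such that:

1. Each $b\varphi_ba_i|_\Delta$ is homothetic to some $b_i\in\mathcal B$, and the sequence $(b_i)$ is $q$-periodic near both ends.
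2. The map $b\varphi_b$ is self-similar at every joint.

*Proof.* Transport the change in Lemma 10 to $\Delta$ by $\upsilon$. This gives a homeomorphism $\eta'$ that fixes $\partial\Delta$ and is self-similar at the tips.

We construct a planar homeomorphism $\psi$ of $\Delta$. Let it be the identity on $\partial\Delta$, and set $\psi a_i=\upsilon(\cdot+i)$ on $\Delta$. At each joint, $\upsilon^{-1}\psi$ is then a dilation on each of two sectors. Extend it over a small half-disc in the $(|x|,t)$ half-plane by interpolating the dilation factor as a function of the angle. Do this periodically near the tips.

What remains, in both source and target, is a Jordan domain that is self-similar near the two tips. By the Schoenflies theorem, extend $\psi$ over a fundamental quadrilateral near each tip, then equivariantly towards the tips, and then over the remaining disc.

Put $\varphi_b=\eta\eta'\psi$. Properties 1 and 2 follow from Lemma 10. ∎

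## 7. Proof of Theorem A

**The limit map.** Start with $b\in\mathcal B$ and replace it by $b\varphi_b$. Make the corresponding replacement on every child, then on every child of a child, and so on. Each replacement preserves the image of the double cone on which it is made.

The children omit an open subset of their parent, and $\mathcal B$ is finite. So the volumes of the images of these double cones decrease by a definite factor in each generation. These images have finitely many shapes up to homothety, so their diameters also tend to zero uniformly. Hence the maps converge uniformly to a map $\Phi_b$.

Each closed child lies in the interior of its parent. Two distinct points eventually do not lie in the same open double cone. It follows that $\Phi_b$ is injective.

By construction, $\Phi_ba_i$ is homothetic to $\Phi_{b_i}$. By the periodicity in Proposition 11, $\Phi_b$ is self-similar at the tips and at the joints of every generation.

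Finiteness and periodicity give $c>0$ with the following property. If a joint $p$ is an endpoint of an interval $I$ of the construction, then $\Phi_b$ is self-similar on $B(p,c|I|)$.

Call *cells* the double cones of all generations, together with the balls $B(p,2^m)$ for such $p$ and $2^m\le c|I|$. Up to similarities of the source and homotheties of the target, $\Phi_b$ has only finitely many restrictions to cells.

*Claim.* Every small ball $B(z,r)$, with $z\in\Gamma$ near $1/2$, lies in a cell of size comparable to $r$.

Let $I$ be a smallest interval of the construction with $z\in I$ and $|I|\ge8r/c$. The children of $I$ have length comparable to their distance from $\partial I$. By minimality, $\operatorname{dist}(z,\partial I)=O(r)$.

If this distance is at most $2r$, or if $|I|/r$ exceeds a large constant, the ball lies in a cell of radius $O(r)$ about an endpoint of $I$. Otherwise it lies in the double cone over $I$, and $|I|=O(r)$. This proves the claim.

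**Finite type.** Translate the joint $1/2$ to the origin. Extend the germ of $\Phi_b$ there, by self-similarity, to a homeomorphism $f:X\to\mathbb R^n$.

Let $\mathcal D$ be the set of similarities $a_{m,i}(z)=2^m(z+i)$, with $m,i\in\mathbb Z$. All cells are in dyadic position, so the claim shows that $f$ has *finite type*:

> For each $r$, the maps $fa|_{B(0,r)}$, $a\in\mathcal D$, form finitely many classes modulo homotheties.

**Making $f$ Lipschitz off $\Gamma$.** Let $W=\{1\le|x|\le2,\ 0\le t\le1\}$. The sets $a(W)$, $a\in\mathcal D$, tile $X\setminus\Gamma$. Colour $a_{m,i}$ with one of four colours according to the parities of $m$ and $i$. Choose open sets $W\subset W_4\Subset W_3\Subset W_2\Subset W_1$ so close to $W$ that the sets $a(W_1)$ of any one colour are disjoint.

At step $h=1,\dots,4$, apply (T6) on each $a(W_h)$ of colour $h$. Do this relative to the closures of the sets $a'(W_h)$ of earlier colours, and with error tending to zero at the frontier. There are finitely many local configurations modulo homotheties, and we make the same change for the same configuration.

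Each step gives a homeomorphism, since the changes are supported in disjoint sets whose diameters tend to zero near $\Gamma$. Each step also preserves finite type. Indeed, the new map on $a(B(0,r))$ is determined by the old map on a fixed larger ball and by one of finitely many colour patterns. After four steps, $f$ has finite type and is locally bi-Lipschitz on $X\setminus\Gamma$.

**Quasisymmetry.** Suppose $d(z,z')\le d(z,z'')$. Rescale by an element of $\mathcal D$ so that the three points lie in a fixed ball and $d(z,z'')+\operatorname{dist}(z,\Gamma)$ is comparable to 1. Up to homothety, $f$ becomes one of finitely many embeddings of that closed ball.

If $d(z,z'')\ge\frac12\operatorname{dist}(z,\Gamma)$, compactness bounds $|f(z)-f(z'')|$ from below and $|f(z)-f(z')|$ from above. Otherwise the three points lie in a fixed compact subset of $X\setminus\Gamma$, on which the finitely many maps are bi-Lipschitz.

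So $f$ is weakly quasisymmetric, and (T7) proves Theorem A. ∎

## 8. Polyhedra and branch sets

*Proof of Theorem B.* The link of an edge is a PL homology $(n-2)$-sphere. It is smoothable: this is classical in dimension three, and in higher dimensions it bounds a contractible PL manifold [Ke].

Near an interior point of an edge, the complex is therefore bi-Lipschitz to an open subset of some $C\times\mathbb R$. Theorem A gives a quasisymmetric chart there. Off the 1-skeleton the complex is a PL manifold, so it has bi-Lipschitz charts.

Let $Z$ be the tangent cone at a vertex $v$. The charts just found make the compact quotient of $Z\setminus\{v\}$ by halving a quasiconformal manifold. By Lemma 8, this quotient is homeomorphic to the corresponding quotient of $\mathbb R^n\setminus\{0\}$.

Approximate that homeomorphism by a quasiconformal one, using (T6), and lift. We get a homeomorphism $Z\to\mathbb R^n$ that commutes with halving and is locally quasisymmetric off $v$. It is weakly quasisymmetric by the argument ending Section 7, with $v$ in place of $\Gamma$ and local quasisymmetry in place of the bi-Lipschitz bound.

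Thus the complex has quasisymmetric charts everywhere. By (T6), its homeomorphism to $M$ can be approximated by a locally quasisymmetric one. By compactness this map is weakly quasisymmetric, and by (T7) it is quasisymmetric.

The edge links of $\Sigma^2H$ are copies of $H$ or PL spheres. In a triangulated 5-manifold, the links of 2-simplices are 2-spheres, so the edge links are PL 3-manifolds. This gives statements 1 and 2. ∎

*Proof of Corollary C.* Let the binary icosahedral group $G$ act on $S^5\subset\mathbb R^4\times\mathbb R^2$ through its free action on $S^3$. The action is free outside its fixed circle. The quotient $S^5/G$ is bi-Lipschitz to the double suspension of the Poincaré homology sphere.

Compose the quotient map with an orientation-preserving quasisymmetric map $S^5/G\to S^5$. The composition is continuous and has degree 120. Off the circle it is locally $K$-quasiconformal for a single $K$.

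Its multiplicity is bounded, so its derivative is in $L^5$. In local coordinates almost every line misses the circle, so the map lies in $W^{1,5}$. Hence it is quasiregular. It fails to be locally injective exactly on the fixed circle. ∎
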